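\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=22cm,width=16cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\PP}{\mathcal P}
\newcommand{\A}{\mathcal A}
\newcommand{\dd}{\mathfrak d}
\newcommand{\Qp}{\overline{\QQ}_p}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Rationality and modularity]{Rationality and modularity of Galois representations of totally real fields}
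\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be an irreducible two-dimensional $p$-adic Galois representation of a totally real field that occurs in the completed cohomology of a definite quaternion algebra. We prove that $\rho$ comes from a classical Hilbert modular form as soon as its Frobenius traces and determinants are integers of a number field and grow polynomially. Nothing is assumed at the places above~$p$. We deduce the potential modularity of totally odd compatible systems of rank two with such traces, without assuming that they are Hodge--Tate or regular. The proof is a transcendence argument for $q$-series.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and description of the results}

This paper is about $p$-adic Galois representations that are \emph{rational} in the sense of Serre~\cite{S1}, meaning that the characteristic polynomials of the Frobenius elements have their coefficients in a number field. It is natural to expect that a finitely ramified semisimple representation with this property, and all the more a compatible system of them, has a geometric origin. In particular it should automatically be well behaved at~$p$. For abelian representations this is a theorem of Serre, Waldschmidt and Henniart~\cite{S1,Wa,Hen}. We will prove a version of it in dimension two, over every totally real field.

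Let $F$ be a totally real field of degree~$n$, with ring of integers~$\OO$ and set of real embeddings~$\Sigma$, and let $p$ be any prime. We fix an isomorphism $\Qp\cong\CC$. Let $\rho:G_F\to\GL_2(\Qp)$ be continuous and unramified outside a finite set~$S$. We take $S$ to consist of all places above finitely many rational primes, including~$p$, and we enlarge it freely. For $v\notin S$, write $X^2-a_vX+d_v$ for the characteristic polynomial of an arithmetic Frobenius at~$v$. Our arithmetic hypothesis is that, for some number field~$E$ and some constant~$C$,
\begin{equation}\label{R}
a_v,\,d_v\in\OO_E\,,\qquad |\tau(a_v)|\le \Nm(v)^C\qquad\text{for all $v\notin S$ and all $\tau:E\to\CC$}\,.
\end{equation}
By the abelian theorem, applied to $\det\rho$, it implies that
\begin{equation}\label{det}
d_v=\epsilon(v)\Nm(v)^w
\end{equation}
for a character $\epsilon$ of finite order and an integer $w\ge0$. Define numbers $a(\mathfrak a)$ and a $q$-series $f$ by
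\begin{equation}\label{deff}
\sum_{\mathfrak a}\frac{a(\mathfrak a)}{\Nm(\mathfrak a)^{s}}=\prod_{v\notin S}\frac1{1-a_v\Nm(v)^{-s}+d_v\Nm(v)^{-2s}}\,,\qquad f=\sum_{\nu\in\OO_+}a(\nu\OO)\,q^\nu\,,
\end{equation}
where the subscript $+$ means totally positive. We call $\rho$ \emph{$p$-adically automorphic} if it occurs in the completed cohomology of a totally definite quaternion algebra over~$F$ (see Definition~\ref{padic}). Such representations move in $p$-adic families, and most of them are not even Hodge--Tate.

\begin{theorem}\label{main}
Let $\rho$ be irreducible and $p$-adically automorphic, and suppose that \eqref{R} holds. Then:

\smallskip
\noindent{\rm (i) [algebraicity]} The function $f$ is algebraic over the field generated by the Hilbert modular forms and their derivatives.

\smallskip
\noindent{\rm (ii) [modularity]} The representation $\rho$ is attached to a holomorphic cuspidal Hilbert eigenform over~$F$. Its weight $(k_\sigma)_{\sigma\in\Sigma}$ satisfies $1\le k_\sigma\le w+1$ and $k_\sigma\equiv w+1\pmod 2$.
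\end{theorem}

For example, suppose that $a_v\in\ZZ$, $|a_v|\le2\Nm(v)^{1/2}$ and $d_v=\Nm(v)$, as for the Tate module of an elliptic curve. Then $\rho$ comes from a form of parallel weight two. In general some of the $k_\sigma$ may be equal to~1. The prime $p$ may be~2 and may ramify in~$F$, and the residual representation is arbitrary.

For compatible systems the automorphic hypothesis can be removed, at the price of enlarging~$F$.

\begin{theorem}\label{compat}
Let $\rho_\lambda:G_F\to\GL_2(E_\lambda)$ be continuous totally odd representations, indexed by the finite places $\lambda$ of a number field~$E$, such that the Zariski closure of each image contains~$\SL_2$. Suppose that there are a finite set~$S$ and numbers $a_v,d_v$ satisfying~\eqref{R} such that, for $v\notin S$ prime to $\Nm(\lambda)$, the representation $\rho_\lambda$ is unramified at~$v$ with Frobenius polynomial $X^2-a_vX+d_v$. Then:

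\smallskip
\noindent{\rm (i) [potential modularity]} There is a finite totally real Galois extension $F'/F$ such that the system $(\rho_\lambda|_{G_{F'}})$ is attached to a holomorphic cuspidal Hilbert eigenform over~$F'$.

\smallskip
\noindent{\rm (ii) [$L$-function]} The Euler product in~\eqref{deff} extends meromorphically to~$\CC$.
\end{theorem}

Condition~\eqref{R} holds for an effective motive of rank two, by Deligne's theorem. So Theorem~\ref{compat} applies to such motives when they are totally odd and not potentially abelian, whatever their Hodge numbers.

\begin{remark}
The earlier results that lead from a two-dimensional Galois representation to a classical form all impose a condition at~$p$. The representation is assumed to be de Rham with distinct weights in the work of Kisin, Emerton, Pan and Thorne~\cite{Ki,Em,P1,Th}, and in the recent classicality theorem of Jiang~\cite{Ji} for Hilbert modular varieties. It is assumed to have finite inertia or equal Hodge--Tate--Sen weights in~\cite{BT,PS,P2}. The same is true of the theorems on compatible systems, in~\cite{KW} over~$\QQ$ and in~\cite{T2,BLGGT} for regular weights. Indeed the de Rham property is usually made part of the definition of a compatible system~\cite{T3}. We know of no published result in dimension two that deduces it from rationality. Finite ramification cannot be omitted: Khare, Larsen and Ramakrishna~\cite{KLR} construct infinitely ramified representations whose Frobenius polynomials are integral and pure for a set of primes of density one.

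Our theorems do not cover rational representations that violate the integrality or the growth condition in~\eqref{R}, and they say nothing about even representations or higher dimension.
\end{remark}

\begin{remark}
The proof of the abelian theorem is a transcendence argument, and it uses the fact that characters can be multiplied. We multiply $q$-series instead. Modulo~$p^m$ the series $f$ is a quasimodular form of weight $O(m)$, and the same is then true of polynomials in~$f$. The box principle gives a polynomial in $f$ and in quasimodular forms which is highly divisible by~$p$. A zero estimate and the product formula force it to vanish.

The conclusion is in the spirit of the Borel--Dwork theorem~\cite{Dw} and of the unbounded denominators theorem of Calegari, Dimitrov and Tang~\cite{CDT}. The zero estimate plays the role of Nesterenko's~\cite{Ne}, but it is needed modulo~$p$, and we obtain it from the operator~$U_p$. The series that we call approximable are close to the nearly overconvergent forms of~\cite{GPR}. Locally analytic vectors were used for classicality by Pan~\cite{P2}, and the duality between Hecke algebras and $q$-expansions is used as in Hida~\cite{Hi}.
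\end{remark}

\noindent{\bf Organization of the paper.}
Section~\ref{sforms} collects what we need about modular forms, and Section~\ref{slead} contains the zero estimate. In Section~\ref{salg} we prove a general algebraicity criterion. We apply it to~$f$ in Section~\ref{sapprox}, and we finish the proof of Theorem~\ref{main} in Section~\ref{smod}. Theorem~\ref{compat} is proved in Section~\ref{scomp}, the only place where potential modularity and patching theorems are quoted.

\section{Quasimodular forms and $p$-adic automorphic forms}\label{sforms}

\subsection{Hilbert modular forms}
For $\alpha\in F$ and $k\in\ZZ^\Sigma$ we put $\alpha^k=\prod_\sigma\sigma(\alpha)^{k_\sigma}$. An integer used as a weight stands for the parallel weight, and $(e_\sigma)$ is the standard basis of~$\ZZ^\Sigma$. For $z\in\HH^\Sigma$ put
\[
q^\nu=\exp\Bigl(2\pi i\sum_\sigma\sigma(\nu)z_\sigma\Bigr)\,,\qquad \theta_\sigma=\frac1{2\pi i}\frac{\partial}{\partial z_\sigma}\,,\qquad\theta^j=\prod_\sigma\theta_\sigma^{j_\sigma}\,.
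\]
Let $\dd$ be the different of~$F$. For a positive integer~$N$, let $\Gamma_N$ be the group of matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(F)$ with $a,d\in1+N\OO$, $b\in\dd^{-1}$ and $c\in N\dd$. Let $M_k(N)$ be the space of holomorphic modular forms of weight~$k$ on~$\Gamma_N$. They have expansions $g=\sum c_g(\nu)q^\nu$ over $\nu\in\OO_+\cup\{0\}$, with coefficients of polynomial growth. We use three standard facts (see~\cite{Fr,Ka,Ra,Sh,Za}).

\begin{itemize}
\item[(a)] A non-constant form has $k_\sigma\ge1$ for all~$\sigma$. If $1\le k_\sigma\le K$ for all $\sigma$, then $\dim M_k(N)=O(K^n)$.
\item[(b)] The space $M_k(N)$ is spanned by forms whose coefficients are integers of a number field. For parallel~$k$, the space $M_k(1)$ is spanned by forms with coefficients in~$\ZZ$.
\item[(c)] Let $g\in M_k(N)$ and $g'\in M_l(N)$ have positive weights. Then $\theta^ig\cdot\theta^jg'$ is a linear combination of the derivatives $\theta^{i+j-t}[g,g']_t$ of the Rankin--Cohen brackets $[g,g']_t\in M_{k+l+2t}(N)$.
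\end{itemize}

From now on $p\mid N$. Let $Q_K$ be the span of~1 and of the spaces $\theta^jM_k(N)$ with $k_\sigma\ge1$, $j_\sigma\ge0$ and $k_\sigma+2j_\sigma\le K$ for all~$\sigma$. Put $Q=\bigcup_KQ_K$. By (a) and~(c),
\begin{equation}\label{dim}
Q_K\,Q_{K'}\subset Q_{K+K'}\,,\qquad \dim Q_K=O(K^{3n})\,.
\end{equation}
The ring $Q$ is graded, with $\theta^jM_k(N)$ in weight $k+2j$. For $\alpha\in\OO_+$, let $[\alpha]$ be the automorphism of~$Q$ that acts by $\alpha^k$ in weight~$k$. For a $\dd^{-1}$-periodic function~$g$, put
\[
(V_\alpha g)(z)=g(\alpha z)\,,\qquad (U_\alpha g)(z)=\frac1{\Nm\alpha}\sum_{b\in\dd^{-1}/\alpha\dd^{-1}}g\Bigl(\frac{z+b}\alpha\Bigr)\,,
\]
so that $c_{U_\alpha g}(\nu)=c_g(\alpha\nu)$. The operator $U_p$ preserves each $M_k(N)$. So does the Hecke operator
\begin{equation}\label{Tpi}
T_\varpi=U_\varpi+\Nm(\varpi)^{-1}\,V_\varpi\,[\varpi]
\end{equation}
for a prime element $\varpi\in\OO_+$ with $\varpi\equiv1\pmod N$. Both commute with $\theta^j$ up to a scalar, and therefore both preserve~$Q_K$.

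\subsection{The derivations}
Let $\mathcal M$ be the field generated by the holomorphic modular forms of all weights on all congruence subgroups of~$\SL_2(F)$. Choose a non-zero form $g_0$ of parallel weight $k_0>0$, and put $\eta_\sigma=\theta_\sigma g_0/(k_0g_0)$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in the group of~$g_0$,
\begin{equation}\label{eta}
\eta_\sigma|_{2e_\sigma}\gamma=\eta_\sigma+X_\sigma\,,\qquad X_\sigma=\frac{\sigma(c)}{2\pi i\,(\sigma(c)z_\sigma+\sigma(d))}\,.
\end{equation}
Arithmetic subgroups of $\SL_2(F)$ are Zariski dense in $\SL_2(\CC)^\Sigma$. Hence modular forms of different weights are linearly independent, and the $\eta_\sigma$ are algebraically independent over~$\mathcal M$. This also justifies the grading of~$Q$. The field $\KK=\mathcal M(\eta_\sigma:\sigma\in\Sigma)$ is stable under the~$\theta_\sigma$, and it is the field of Theorem~\ref{main}(i).

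Let $\delta_\sigma=\partial/\partial\eta_\sigma$. Let $W_\sigma$ be the derivation of~$\KK$ that multiplies an element of weight~$k$ by~$k_\sigma$, where $\eta_\sigma$ has weight~$2e_\sigma$. As in the elliptic case~\cite[\S5.3]{Za}, we have $[W_\sigma,\delta_\sigma]=-2\delta_\sigma$ and
\begin{equation}\label{deltatheta}
\delta_\sigma\theta^jg=j_\sigma(k_\sigma+j_\sigma-1)\,\theta^{j-e_\sigma}g\qquad\text{for $g$ modular of weight $k$}\,.
\end{equation}
A substitution $s:g(z)\mapsto g(\alpha z+b)$, with $\alpha\in F_+$ and $b\in F$, preserves the modular forms of each weight. It sends $\eta_\sigma$ to $\sigma(\alpha)^{-1}\eta_\sigma$ plus an element of~$\mathcal M$. Therefore
\begin{equation}\label{commute}
\delta_\sigma\, s=\sigma(\alpha)^{-1}\,s\,\delta_\sigma\,.
\end{equation}
Let $\overline\KK$ be the field of meromorphic functions on $\HH^\Sigma$ that are algebraic over~$\KK$. The derivations $W_\sigma$ and $\delta_\sigma$ extend uniquely to~$\overline\KK$. By uniqueness, their commutation relations and~\eqref{commute} remain true there.

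Let $\A\subset Q$ be the ring generated by the $\theta^jg$, where $g$ runs over the forms on~$\Gamma_1$ of positive parallel weight with coefficients in~$\ZZ$. By~\eqref{deltatheta} it is stable under the~$\delta_\sigma$.

\begin{lemma}\label{indep}
The ring $\A$ contains $3n$ homogeneous elements $b_1,\dots,b_{3n}$ that are algebraically independent over~$\CC$.
\end{lemma}
\begin{proof}
The $3n$ derivations $\theta_\sigma,W_\sigma,\delta_\sigma$ act on the field $\CC(\A)$, and it suffices to show that they are linearly independent over it. Suppose that $\sum_\sigma(x_\sigma\theta_\sigma+y_\sigma W_\sigma+t_\sigma\delta_\sigma)=0$. By~(b), this field contains modular functions $J_1,\dots,J_n$ with non-zero Jacobian. Applying the relation to them gives $x_\sigma=0$. Applying it to a non-zero $\theta_\sigma J_i$, which is modular of weight~$2e_\sigma$, gives $y_\sigma=0$. Applying it to $\theta_\sigma g$ then gives $t_\sigma=0$.
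\end{proof}

\begin{lemma}\label{structure}
Let $g\in\overline\KK$ be holomorphic. Suppose that $W_\sigma g=k_\sigma g$ for all~$\sigma$, where $k\in\ZZ^\Sigma$, and that $\delta^jg=0$ for all but finitely many~$j$. Then every $\delta^jg$ is holomorphic. If $\delta^jg$ is killed by all the~$\delta_\sigma$, then it is modular of weight $k-2j$ for a subgroup of finite index in~$\Gamma_1$.
\end{lemma}
\begin{proof}
First let $u\in\overline\KK$ be killed by the $\delta_\sigma$, and let $W_\sigma u=l_\sigma u$ with $l\in\ZZ^\Sigma$. Let $u^r+c_1u^{r-1}+\dots+c_r=0$ be its minimal equation over~$\KK$. Differentiating this equation, we find $\delta_\sigma c_i=0$ and $W_\sigma c_i=il_\sigma c_i$. So $c_i$ is a meromorphic modular form of weight~$il$. For $\gamma$ in a congruence subgroup, all the functions $u|_l\gamma$ are then roots of the same equation. Hence $u$ is modular for a subgroup of finite index.

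This applies to each of the functions $u_j=\sum_i(-\eta)^i\delta^{i+j}g/i!$. We have $g=\sum_j\eta^ju_j/j!$, so \eqref{eta} gives
\[
g|_k\gamma=\sum_j\frac{(\eta+X)^j\,u_j}{j!}=\sum_j\frac{X^j\,\delta^jg}{j!}
\]
for $\gamma$ in a subgroup of finite index. The left-hand side is holomorphic. By Zariski density, near any given point we can choose finitely many $\gamma$ and solve these linear equations for the $\delta^jg$ with holomorphic coefficients.
\end{proof}

\subsection{$p$-adic automorphic forms}
For a quaternion algebra $B$ over~$F$, write $B_f$ for its finite adeles and $B_p=B\otimes\QQ_p$.

\begin{defi}\label{padic}
The representation $\rho$ is \emph{$p$-adically automorphic} if the following data exist: a totally definite quaternion algebra~$B$, split at the finite places outside~$S$; a compact open subgroup $\UU^p$ of the prime-to-$p$ part of~$B_f^\times$, maximal outside~$S$; a finite extension $L/\QQ_p$; and a non-zero continuous function
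\[
\phi:\ B^\times\backslash B_f^\times/\UU^p\to L\qquad\text{with}\qquad T_v\phi=a_v\phi\,,\quad\Nm(v)\,S_v\phi=d_v\phi\quad(v\notin S)\,.
\]
Here $T_v$ and $S_v$ are the usual double coset operators.
\end{defi}

\section{Leading exponents}\label{slead}

Fix $\xi\in\RR_{>0}^\Sigma$ such that the linear form $h(\nu)=\sum_\sigma\xi_\sigma\sigma(\nu)$ is injective on~$F$. The number of $\nu\in\OO_+$ with $h(\nu)\le x$ is $O(x^n)$, and $\Nm\nu=O(h(\nu)^n)$ on~$\OO_+$.

In this section we consider series $g$ with exponents in $\OO_+\cup\{0\}$ whose coefficients are bounded and lie in a finite extension of~$\QQ_p$. By~(b), all elements of~$Q$ are of this kind. Put $\|g\|=\max_\nu|c_g(\nu)|_p$. For $g\ne0$, let $\lead g$ be the exponent~$\nu$ with $|c_g(\nu)|_p=\|g\|$ for which $h(\nu)$ is smallest. By Gauss's lemma the norm is multiplicative and $\lead(gg')=\lead g+\lead g'$. Series with distinct leading exponents are linearly independent.

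\begin{prop}\label{zero}
There is a constant $C$ such that $h(\lead g)\le K^C$ for all $K\ge2$ and all non-zero $g\in Q_K$.
\end{prop}
\begin{proof}
Put $P=p^2$. The classes modulo~$P$ of the leading exponents of the non-zero elements of~$Q$ form a submonoid of the finite group $\OO/P\OO$, and hence a subgroup. For each of these classes choose one element of~$Q$ realizing it. Let $A\ge1$ be an integer such that all the chosen elements~$e$ satisfy $e\in Q_A$ and $h(\lead e)\le A$.

Start from $g_0=g$. Given $g_i$, take one of the chosen elements~$e$ for which $P$ divides $\lead(eg_i)$, and put $g_{i+1}=U_P(eg_i)$. Then $g_i\in Q_{K+iA}$ and $\lead g_{i+1}=\lead(eg_i)/P$. So the numbers $x_i=h(\lead g_i)$ satisfy
\[
x_i/P\ \le\ x_{i+1}\ \le\ (x_i+A)/P\,.
\]
Suppose that $x_0\ge AP^J$ for some $J\ge1$. For $i<J$ we then have $x_i\ge A$, and so $0<x_{i+1}\le x_i/2$. It follows that the $2^J$ products of distinct elements of $\{g_0,\dots,g_{J-1}\}$ have distinct leading exponents. They all lie in $Q_{J(K+JA)}$, so by~\eqref{dim}
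\[
2^J=O\bigl((JK+J^2A)^{3n}\bigr)\,.
\]
This forces $J=O(\log K)$, which is the assertion.
\end{proof}

The next statement belongs to Katz's theory of $p$-adic modular forms~\cite{Ka}. We include a short proof based on Proposition~\ref{zero}.

\begin{prop}\label{diamond}
If $\alpha\in\OO_+$ and $\alpha\equiv1\pmod N$, then $\|[\alpha]g\|\le\|g\|$ for all $g\in Q$.
\end{prop}
\begin{proof}
Suppose that $\|[\alpha]g\|>\|g\|$. Multiplying $g$ by a non-zero cusp form preserves this inequality, since $\alpha$ is a $p$-adic unit. So we may assume that all homogeneous components of~$g$ have constant term zero. Let $g\in Q_K$.

The series $[\alpha]g$ depends $p$-adically continuously on~$\alpha$. By Dirichlet's theorem there are therefore prime elements $\varpi\in\OO_+$ of arbitrarily large norm with $\varpi\equiv1\pmod N$ and $\|[\varpi]g\|>\|g\|$. For such~$\varpi$ the second term of~\eqref{Tpi} dominates the first, so $\lead(T_\varpi g)$ is a non-zero multiple of~$\varpi$. But $T_\varpi g\in Q_K$, and we contradict Proposition~\ref{zero} when $\Nm\varpi$ is large.
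\end{proof}

\section{An algebraicity criterion}\label{salg}

\begin{defi}
Let $g$ be a series with exponents in $\OO_+\cup\{0\}$.

(1) It is \emph{moderate} if its coefficients are integers of a number field~$E$ and, for some~$C$, we have $|\tau(c_g(\nu))|\le C(1+h(\nu))^C$ for all $\nu$ and all $\tau:E\to\CC$.

(2) It is \emph{approximable} if there are a constant~$C$, a finite extension $L/\QQ_p$ and elements $g_m\in Q_{Cm}$ with coefficients in~$\OO_L$ such that $\|g-g_m\|\le p^{-m}$ for all $m\ge1$.

(3) It is approximable \emph{of weight} $k\in\ZZ^\Sigma$ if, in addition, $[\alpha]g_m\to\alpha^kg$ for all $\alpha\in\OO_+$ with $\alpha\equiv1\pmod N$.
\end{defi}

A moderate series defines a holomorphic function on~$\HH^\Sigma$. The elements of~$\A$ are moderate and approximable.

\begin{theorem}\label{criterion}
{\rm (i)} Any $3n+1$ moderate approximable series are algebraically dependent over~$\QQ$.

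\noindent{\rm (ii)} Let $g$ be moderate and approximable of weight~$k$. Then $g\in\overline\KK$, and $W_\sigma g=k_\sigma g$ for all~$\sigma$. Moreover there is a non-zero $\Delta\in\A[g]$ such that the ring $\A[g,1/\Delta]$ is stable under the~$\delta_\sigma$.
\end{theorem}
\begin{proof}
(i) Put $r=3n+1$ and call the series $f_1,\dots,f_r$. We may take the same $E$, $L$ and~$C$ for all of them. The implied constants below depend only on the~$f_i$.

Taking differences of successive approximations, we write $f_i=\sum_{t\ge0}f_{i,t}$. Here $f_{i,t}\in Q_{C(t+1)}$ has coefficients in~$\OO_L$, and $\|f_{i,t}\|\le p^{-t}$. Let $R\in\ZZ[X_1,\dots,X_r]$ have degree at most~$D$, and let $m\ge D$. Expand $R(f_1,\dots,f_r)$, and discard the products whose indices~$t$ add up to at least~$m$. By~\eqref{dim} we obtain
\begin{equation}\label{approxR}
\|R(f_1,\dots,f_r)-G_m\|\le p^{-m}\quad\text{for some $G_m\in Q_{2Cm}$ with coefficients in $\OO_L$}\,.
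\end{equation}
The elements of $Q_{2Cm}$ with coefficients in~$\OO_L$ form a free $\OO_L$-module of rank $O(m^{3n})$. So the series $R(f_1,\dots,f_r)$ fall into at most $\exp(O(m^r))$ classes modulo~$p^m$. On the other hand, there are at least $2^{D^{r+1}/r!}$ polynomials of degree at most~$D$ with coefficients in $\{0,1,\dots,2^D\}$. Take
\[
D=T^{2r+1}\,,\qquad m=T^{2r+2}
\]
with $T$ a large integer, so that $D^{r+1}/m^r=T^{r+1}$. By the box principle there is a non-zero~$R$ of degree at most~$D$, with coefficients of absolute value at most~$2^D$, such that $G=R(f_1,\dots,f_r)$ satisfies $\|G\|\le p^{-m}$.

Suppose that $G\ne0$. Write $\|G\|=p^{-\mu}$, and put $M=\lfloor\mu\rfloor+1>m$. Apply~\eqref{approxR} with $M$ in place of~$m$. It shows that $G$ has the same leading exponent~$\nu$ as an element of $Q_{2CM}$. By Proposition~\ref{zero}, $h(\nu)\le M^{O(1)}$.

The coefficient $c=c_G(\nu)$ is a non-zero integer of~$E$ with $|c|_p=p^{-\mu}$. It involves only the coefficients of the~$f_i$ at exponents $\nu'$ with $h(\nu')\le h(\nu)$. There are $M^{O(1)}$ of these, and all their conjugates are bounded by $M^{O(1)}$. Hence every conjugate of~$c$ is at most $\exp(O(D\log M))$, and
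\[
(M-1)\log p\ \le\ \log|\Nm_{E/\QQ}(c)|\ =\ O(D\log M)\ =\ O\bigl(M^{1-\frac1{2r+2}}\log M\bigr)\,.
\]
This is impossible for large~$T$. So $G=0$.

(ii) By (i) and Lemma~\ref{indep}, there is a non-zero $R\in\ZZ[X_0,\dots,X_{3n}]$ with $R(g,b_1,\dots,b_{3n})=0$, and $g\in\overline\KK$. Give $X_0$ the weight~$k$ and $X_i$ the weight of~$b_i$. Let $R=\sum_lR_l$ be the decomposition by weight.

The elements $R(g_m,b_1,\dots,b_{3n})$ of~$Q$ tend to zero. By Proposition~\ref{diamond}, so do their images under~$[\alpha]$. In the limit we get
\[
\sum_l\alpha^l\,R_l(g,b_1,\dots,b_{3n})=0\qquad(\alpha\in\OO_+,\ \alpha\equiv1\bmod N)\,.
\]
These $\alpha$ are Zariski dense in $(\CC^\times)^\Sigma$, so each $R_l$ is itself a relation.

Now choose a non-zero homogeneous relation~$R$ of least degree in~$X_0$. This degree is positive, and so $\Delta=(\partial R/\partial X_0)(g,b_1,\dots,b_{3n})$ is non-zero. Apply $W_\sigma$ to the relation and subtract Euler's identity. This gives $\Delta\cdot(W_\sigma g-k_\sigma g)=0$. Applying $\delta_\sigma$ instead gives $\Delta\cdot\delta_\sigma g\in\A[g]$, which proves the last assertion.
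\end{proof}

\section{The $q$-series of a $p$-adic eigenform}\label{sapprox}

Let $\rho$ be as in Theorem~\ref{main}. We enlarge $E$ so that it contains all the fields $\sigma(F)$, and $L$ so that it contains~$E$. By \eqref{R} and~\eqref{det}, all conjugates of the Frobenius eigenvalues at~$v$ are bounded by a fixed power of~$\Nm(v)$. Hence the series $f$ of~\eqref{deff} is moderate. Part~(i) of Theorem~\ref{main} therefore follows from Theorem~\ref{criterion} and the next proposition.

\begin{prop}\label{approx}
Let $N$ be sufficiently divisible, with prime factors exactly the primes below~$S$. Then $f$ is approximable of parallel weight $w+1$.
\end{prop}
\begin{proof}
\emph{Step 1: an analytic eigenvector.} The continuous $L$-valued functions on $B^\times\backslash B_f^\times/\UU^p$ form an admissible Banach representation of~$B_p^\times$. The Hecke eigenspace of Definition~\ref{padic} is a closed subrepresentation. In such a representation the locally $\QQ_p$-analytic vectors are dense~\cite[Theorem~7.1]{ST}. So we may assume that $\phi$ is locally analytic, with supremum norm $\|\phi\|=1$.

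By~\eqref{det}, the centre acts on~$\phi$ through a power of the cyclotomic character times a character of finite order. In particular $\phi$ is fixed by an open subgroup of
\[
Z^1=\{z\in(F\otimes\QQ_p)^\times:\Nm z=1\}\,.
\]

\emph{Step 2: polynomial approximation.} We have $B\otimes_\QQ\Qp\cong\prod_\sigma M_2(\Qp)$. Call a polynomial function on~$B_p$ \emph{balanced of degree~$s$} if it is homogeneous of degree~$s$ on each of these factors. The balanced polynomials of degree~1 are the matrix coefficients of the tensor product of the $n$ standard representations, and the kernel of this representation on $B_p^\times$ is~$Z^1$. They form a space defined over~$\QQ_p$. We can therefore choose $\QQ_p$-valued balanced polynomials $y_0,\dots,y_{3n}$ of degree~1 that are local coordinates on $B_p^\times/Z^1$ at the identity.

By Step~1, for $u$ close to~1 we have an expansion
\begin{equation}\label{taylor}
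\phi(xu^{-1})=\sum_{i}\phi_i(x)\,\bigl(y(u)-y(1)\bigr)^i\,,\qquad\|\phi_i\|\le C^{1+|i|}\,,
\end{equation}
where $i$ runs over multi-indices. Let $\UU_p$ be a principal congruence subgroup of the units of a maximal order of~$B_p$. If its level is deep enough, then \eqref{taylor} holds on~$\UU_p$, with the term of index~$i$ bounded by $Cp^{-|i|}$. For deep enough level we also have, with $\UU=\UU^p\UU_p$, that every $\gamma\in B^\times\cap x\,\UU x^{-1}$ is a unit of~$\OO$ of norm~1. Indeed $\gamma/\bar\gamma$ is a root of unity because $B$ is definite, and it is $p$-adically close to~1. So $\gamma$ is central, and its norm $\pm1$ is also close to~1.

Let $\PP_m$ be the space of $L$-valued functions $\phi'$ on $B^\times\backslash B_f^\times/\UU^p$ such that, for each~$x$, the function $u\mapsto\phi'(xu^{-1})$ on~$\UU_p$ is a sum of balanced polynomials of degree at most~$m$. It is finite-dimensional and stable under the Hecke operators. Truncate~\eqref{taylor} at a representative~$x$ of each of the finitely many classes in $B^\times\backslash B_f^\times/\UU$. The result is well defined, because balanced polynomials are invariant under units of norm~1. We obtain a constant $m_0$ and functions
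\begin{equation}\label{phim}
\phi^{(m)}\in\PP_{m+m_0}\qquad\text{with}\qquad\|\phi-\phi^{(m)}\|\le p^{-m}\,.
\end{equation}

\emph{Step 3: the eigenvalues on $\PP_m$.} The space $\PP_m\otimes\Qp$ is a direct sum of spaces of classical forms on~$B^\times$ of level~$\UU$. Their weights are
\[
\bigotimes_\sigma\ \mathrm{Sym}^{k_\sigma-2}\otimes{\det}^{j_\sigma}\,,\qquad j_\sigma\ge0\,,\quad k_\sigma-2+2j_\sigma=s\le m\,.
\]
So the Hecke operators are simultaneously diagonalizable. By the Jacquet--Langlands correspondence (see~\cite{Hi}), each system of eigenvalues is that of a Hilbert eigenform of weight~$k$, normalized to have motivic weight $s+1$, with conductor bounded in terms of~$\UU$. This form is cuspidal, except that the characters of the reduced norm give Eisenstein series of weight~2.

The series $f'$ attached to such a system by~\eqref{deff} is therefore equal to $\theta^jg$, where $g$ is the component of the eigenform indexed by~$\OO$, with the terms not prime to~$S$ removed. For a suitable~$N$ independent of~$m$ we have $g\in M_k(N)$. Thus $f'$ lies in $Q_{m+2}$ and has parallel weight $s+2$.

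We also take $N$ so divisible that, for $\alpha\in\OO_+$ with $\alpha\equiv1\pmod N$, we have $\epsilon(\alpha\OO)=1$ and $\alpha$ lies in~$\UU$ at the places of~$S$. The operator $S_\alpha$ attached to the ideal $\alpha\OO$ then acts on the above system by $\Nm(\alpha)^s$, and it acts on~$\phi$ by $\Nm(\alpha)^{w-1}$.

\emph{Step 4: duality.} Let $\TT$ be the polynomial ring over~$\OO_L$ in the $T_v$ and~$S_v$, and let $\Lambda:\TT\to\OO_L$ be the system of eigenvalues of~$\phi$. Define $t_\nu\in\TT$ by the Euler product in~\eqref{deff}, with $T_v$ and $\Nm(v)S_v$ in place of $a_v$ and~$d_v$. Then $f=\sum_\nu\Lambda(t_\nu)q^\nu$.

Let $\TT_m$ be the image of~$\TT$ in the endomorphisms of $\PP_{m+m_0}$. The elements of~$\TT$ have norm at most~1, so $\TT_m$ is a free $\OO_L$-module of finite rank. If $t\in\TT$ maps to zero in~$\TT_m$, then $\Lambda(t)\phi=t(\phi-\phi^{(m)})$, and \eqref{phim} gives $\Lambda(t)\equiv0\pmod{p^m}$. So $\Lambda$ induces a linear map $\TT_m\to\OO_L/p^m$. Lift it to a linear map $\Lambda_m:\TT_m\to\OO_L$, and put
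\[
g_m=\sum_\nu\Lambda_m(t_\nu)\,q^\nu\,.
\]
Then $\|f-g_m\|\le p^{-m}$. By Step~3, the map $\Lambda_m$ is a linear combination of characters of~$\TT_m$. Hence $g_m\in Q_{m+m_0+2}$, and
\[
[\alpha]g_m=\Nm(\alpha)^2\sum_\nu\Lambda_m(S_\alpha t_\nu)\,q^\nu\equiv\Nm(\alpha)^{w+1}f\pmod{p^m}\,.\qedhere
\]
\end{proof}

\section{From algebraicity to modularity}\label{smod}

We now know that $f\in\overline\KK$, that $W_\sigma f=(w+1)f$, and that a ring $\A[f,1/\Delta]$ is stable under the~$\delta_\sigma$. For a prime element $\varpi\in\OO_+$ prime to~$N$, the Euler product gives $U_\varpi f+d_\varpi V_\varpi f=a_\varpi f$. It also gives $U_pf=0$. By~\eqref{commute}, each function $u=\delta^jf$ is $\dd^{-1}$-periodic and satisfies
\begin{equation}\label{hecke}
U_\varpi u+\varpi^{-2j}d_\varpi\,V_\varpi u=\varpi^{-j}a_\varpi\,u\,,\qquad U_pu=0\,.
\end{equation}
So each application of $\delta_\sigma$ divides the Hecke eigenvalues by~$\sigma(\varpi)$. The next lemma shows that this cannot go on for ever, because the denominators of~$u$ involve only finitely many primes.

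\begin{lemma}\label{nilp}
We have $\delta_\sigma^jf=0$ for all $\sigma\in\Sigma$ and all integers $j>nw/2$.
\end{lemma}
\begin{proof}
The series $\Delta$ is moderate. Let $\beta q^{\nu_0}$ be its non-zero term for which $h(\nu_0)$ is smallest. There is an $\varepsilon>0$ such that $h(\nu-\nu_0)\ge\varepsilon(1+h(\nu))$ for all the other exponents~$\nu$ of~$\Delta$. This inequality persists, with a smaller~$\varepsilon$, when $\xi$ is moved slightly. Hence there is an open convex cone $\mathcal C$ containing~$\xi$ such that, for $\operatorname{Im}z\in\mathcal C$ far from the origin, the term $\beta q^{\nu_0}$ exceeds the sum of the absolute values of the other terms.

In this tube domain we can expand $1/\Delta$ as a geometric series. Every element $u$ of $\A[f,1/\Delta]$ is therefore holomorphic there, with a Fourier expansion
\begin{equation}\label{tube}
u=\sum_{\nu\in\OO}c(\nu)\,q^\nu\,,\qquad c(\nu)\in\OO_E[1/\beta]\,.
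\end{equation}

Let $u=\delta_\sigma^jf$ be non-zero, and choose $\nu$ with $c(\nu)\ne0$. We have $\nu\ne0$, because $U_pu=0$. By Hecke's equidistribution theorem~\cite{He}, there are prime elements $\varpi\in\OO_+$ of arbitrarily large norm whose real embeddings have ratios so close to~1 that $\varpi\xi$ and $\varpi^{-1}\xi$ lie in~$\mathcal C$. Choose one that lies above a rational prime~$\ell$ which is unramified in~$E$ and prime to $N$, $\nu$, $\beta$ and~$c(\nu)$.

When $\operatorname{Im}z$ is a large multiple of~$\xi$, we can insert~\eqref{tube} into all three terms of the first relation in~\eqref{hecke}. Put $a'=\sigma(\varpi)^{-j}a_\varpi$ and $d'=\sigma(\varpi)^{-2j}d_\varpi$. Comparing coefficients gives $c(\varpi\nu)=a'c(\nu)$ and $c(\varpi^2\nu)=(a'^2-d')\,c(\nu)$. Therefore
\[
d'\,c(\nu)^2=c(\varpi\nu)^2-c(\nu)\,c(\varpi^2\nu)\,,
\]
and $d'$ is integral at the primes above~$\ell$. At a prime of~$E$ dividing $\sigma(\varpi)$, the valuation of $\sigma(\varpi)$ is~1. By~\eqref{det}, the valuation of $d_\varpi$ is at most~$nw$. So $2j\le nw$.
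\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}{\rm(ii)}]
We have $f\ne0$, since $a(\OO)=1$. By Lemma~\ref{nilp} there is a multi-index~$j$ such that $u=\delta^jf$ is non-zero and is killed by all the~$\delta_\sigma$. By Lemma~\ref{structure}, the function $u$ is holomorphic, and it is modular of weight
\[
k=w+1-2j
\]
for a subgroup of finite index in~$\Gamma_1$.

If $n\ge2$, this subgroup is a congruence subgroup by Serre's theorem~\cite{S2}, and $u$ is holomorphic at the cusps by Koecher's principle.

If $n=1$, then \eqref{tube} is a Laurent series with a pole of finite order. The relations~\eqref{hecke} hold for all primes not dividing~$N$, and $U_\ell u=0$ for $\ell\mid N$. It follows that $c(\pm t)=c(\pm1)\,a(t)\,t^{-j}$ for $t\ge1$. For $\ell\nmid N$ the numbers $a(\ell)$ and $a(\ell^2)$ are not both zero, so $c(-1)=0$. Thus $u$ has coefficients of polynomial growth and is holomorphic at the cusps. Remove from~$u$ the terms whose exponent is not prime to~$\beta$. What remains is a non-zero modular form for a subgroup of finite index, and by~\eqref{tube} it has bounded denominators. Such a form is modular for a congruence subgroup, by~\cite[Theorem~1.0.1]{CDT} and its extension to algebraic coefficients in~\cite[\S6.3]{CDT}. We replace $u$ by this form, and \eqref{hecke} still holds for almost all~$\varpi$.

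In both cases $u$ is a congruence modular form. It is not constant, since $U_pu=0$, and so $k_\sigma\ge1$ for all~$\sigma$. By Chevalley's theorem on units~\cite{Ch}, there is a multiple $N'$ of~$N$ such that $u$ is invariant under the principal congruence subgroup of level~$N'$ of the totally positive part of $\GL_2(F)$. Extending $u$ by zero to the other connected components, we obtain a holomorphic adelic form of weight~$k$ and level~$N'$.

We may assume that for all primes $\varpi\in\OO_+$ with $\varpi\equiv1\pmod{N'}$ the relation~\eqref{hecke} holds and $\epsilon(\varpi)=1$. Then $\varpi^{-2j}d_\varpi=\varpi^{k-1}$, so the left-hand side of~\eqref{hecke} is the classical Hecke operator applied to~$u$. In the normalization of motivic weight~$w$, its eigenvalue is~$a_\varpi$. The Hecke operators away from~$N'$ commute, so this simultaneous eigenspace contains an eigenform for all of them.

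Let $\rho'$ be the semisimple Galois representation attached to this eigenform. It is given by~\cite{T1,RT,Ja} if the form is cuspidal, and it is a sum of two characters otherwise. Let $F^*$ be the narrow ray class field of conductor~$N'$. Then $\rho$ and $\rho'$ have the same Frobenius traces at almost all primes that split completely in~$F^*$. By Chebotarev's theorem, their restrictions to $G_{F^*}$ are isomorphic.

The finite abelian group $\mathrm{Gal}(F^*/F)$ thus acts on the non-zero space $\mathrm{Hom}_{G_{F^*}}(\rho',\rho)$. An eigenvector is a non-zero map $\rho'\otimes\chi\to\rho$ for some character~$\chi$ of finite order. It is an isomorphism, because $\rho$ is irreducible. So the eigenform is cuspidal, and $\rho$ is attached to its twist by~$\chi$.
\end{proof}

\section{Compatible systems}\label{scomp}

We quote three results. None of them requires any hypothesis of $p$-adic Hodge theory.

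\smallskip
(A) Consider a compatible system of semisimple representations of~$G_F$ over the fields~$\QQ_p$. Let $G_p$ be the identity component of the Zariski closure of the image at~$p$, and let $\Gamma_p$ be the part of the image lying in~$G_p$. For a set of primes~$p$ of density one, the image of~$\Gamma_p$ in the adjoint group has as its preimage in the simply connected cover a hyperspecial maximal compact subgroup. This is Larsen's theorem~\cite[Theorem~3.17]{La}.

\smallskip
(B) Let $p\ge7$, and let $\bar\rho:G_F\to\GL_2(\mathbb F_p)$ be totally odd, with image containing $\SL_2(\mathbb F_p)$. Then $\bar\rho$ becomes modular over a totally real Galois extension $F_1/F$ which is linearly disjoint from the field cut out by~$\bar\rho$ and in which the places above~$p$ split completely. This is Taylor's potential modularity theorem, in the form given by Snowden~\cite{Sn}.

\smallskip
(C) Let $p\ge7$ split completely in a totally real field~$F_1$. Let $\rho:G_{F_1}\to\GL_2(\ZZ_p)$ be continuous, totally odd and finitely ramified, with determinant of the form~\eqref{det}. Suppose that $\bar\rho$ is modular and that its image contains $\SL_2(\mathbb F_p)$. Then $\rho$ becomes $p$-adically automorphic over a solvable totally real extension of~$F_1$.

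Statement (C) is the part of Pan's proof of the residually irreducible case of the Fontaine--Mazur conjecture that precedes the use of the de Rham condition. The patching argument of~\cite[\S8]{P1} shows that $\rho$ defines a point of the big Hecke algebra. The Hecke eigenspace at every such point is non-zero by~\cite[\S3.5]{P1}; see also~\cite{PT}.

\begin{proof}[Proof of Theorem~\ref{compat}]
Apply (A) to the representations $\bigoplus_{\lambda\mid p}\rho_\lambda$, regarded over~$\QQ_p$. In the resulting set of density one, choose a prime $p\ge7$ that splits completely in~$E$ and in~$F$, and choose $\lambda\mid p$. Projection to~$\rho_\lambda$ maps the simply connected cover of the derived group of $G_p$ onto~$\SL_2$, and this map is the projection to a direct factor. So, after conjugation, the projective image of~$\rho_\lambda$ contains the image of $\SL_2(\ZZ_p)$. This group is perfect, so taking commutators shows that the image of~$\rho_\lambda$ contains it.

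By (B) and~(C) there are a totally real Galois extension $F_1/F$ and a solvable totally real extension $F_2/F_1$ such that $\rho_\lambda|_{G_{F_2}}$ is $p$-adically automorphic. This restriction is irreducible, by the hypothesis on the Zariski closure. It satisfies~\eqref{R}, because its Frobenius eigenvalues are powers of those of~$\rho_\lambda$. By Theorem~\ref{main} it is attached to a Hilbert eigenform.

The Galois closure $F'$ of $F_2/F$ is solvable over~$F_2$. By solvable base change, $\rho_\lambda|_{G_{F'}}$ is attached to a Hilbert eigenform as well. The other members of the system are attached to the same form, since they have the same Frobenius polynomials. This proves~(i).

Part~(ii) follows by Taylor's argument~\cite{T2}. By cyclic descent, the system is modular over every field $F''$ between $F$ and~$F'$ for which $\mathrm{Gal}(F'/F'')$ is solvable. Brauer's induction theorem then expresses the Euler product as a product of integral powers of partial $L$-functions of cusp forms over such fields, twisted by characters of finite order. Each of these is entire.
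\end{proof}

\end{document}
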